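\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sF}{\mathscr{F}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title{Continuity of Solutions to Stochastic Porous Medium Equations with Nonlinear Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study stochastic partial differential equations of porous medium, fast diffusion and Stefan type, driven by nonlinear multiplicative and nonlinear gradient noise. Combining De Giorgi iteration with a count of the scales at which the noise is large, we prove in every dimension that bounded entropy solutions (for the Stefan problem, their temperatures) are almost surely continuous in space and time. For the diffusion $\Delta u^m$ and the noise flux $u^q$, we then obtain H\"older continuity when $q\ge (m+1)/2$. This threshold is sharp: whenever $1/2<q<(m+1)/2$ and $q\neq1$, we construct a bounded solution which almost surely is not H\"older continuous of any order.
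\end{abstract}

AMS Subject Classification: 60H15; 35K65; 35B65

Keywords: Stochastic porous medium equation, Stochastic Stefan problem, Conservative noise, De Giorgi iteration, H\"older continuity

\section{Introduction}

The subject of this paper is the quasi-linear stochastic partial differential equation (SPDE)
\begin{equation}\label{eq}
\begin{split}
du=\,&\bigl[\Delta\Phi(u)+\dv\bigl(a(x,u)\nabla u+F\bigr)+f\bigr]\,dt\\
&+\bigl[b^k(x,u)\cdot\nabla u+g^k\bigr]\,dW^k_t,\qquad (t,x)\in Q:=(0,T)\times\cO,
\end{split}
\end{equation}
where $a:=\frac12 b^k\otimes b^k$. Repeated indices are summed, $\cO$ is an open subset of $\bR^n$ or the torus $\mathbb T^n$, and the $W^k$ are independent Brownian motions. The function $\Phi$ is nondecreasing and may be degenerate or singular. The random fields $F,f,g$ may depend on $u$. Solutions are understood in the entropy sense (see Definition \ref{def sol}). The main example is
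\begin{equation}\label{model}
du=\Delta(|u|^{m-1}u)\,dt+\dv\bigl(|u|^{q-1}u\,e^k(x)\bigr)\circ dW^k_t+G^k(x,u)\,d\widetilde W^k_t,
\end{equation}
with $m>0$, $q>1/2$, vector fields $e^k$, and $\widetilde W$ independent of $W$.

The solvability of such equations is well understood. We refer to Barbu, Da Prato and R\"ockner \cite{BDR} for the variational theory, to Dareiotis, Gerencs\'er and Gess \cite{DGG} for nonlinear multiplicative noise, and to Gess and Souganidis \cite{GS}, Dareiotis and Gess \cite{DG20} and Fehrman and Gess \cite{FG} for nonlinear gradient noise. With $q=m/2$, \eqref{model} is a generalized Dean--Kawasaki equation, which models the fluctuations of a zero range process. When $\Phi$ is constant on an interval, \eqref{eq} is a stochastic two-phase Stefan problem (see \cite{BD}).

Without noise, the regularity theory rests on the following two theorems (see \cite{CF,DF,DGV} for the first and \cite{CE,DiB} for the second).

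\begin{thm}\label{cl1}
For $m>0$, locally bounded weak solutions of $\partial_tu=\Delta(|u|^{m-1}u)$ are locally H\"older continuous.
\end{thm}

\begin{thm}\label{cl2}
Let $\Phi(\xi)=(\xi-1)^+-\xi^-$. If $u$ is a locally bounded weak solution of $\partial_tu=\Delta\Phi(u)$, then the temperature $\Phi(u)$ is continuous.
\end{thm}

Much less is known in the stochastic case. For the porous medium equation, continuity has been obtained for \emph{linear} multiplicative noise, which an exponential change of unknown removes (Barbu and R\"ockner \cite{BR}, Gess \cite{Gess}). For nonlinear noise there are supremum estimates (Dareiotis and Gess \cite{DG19}), fractional Sobolev estimates (\cite{GS}, and Bruno, Gess and Weber \cite{BGW}), and Lipschitz bounds for special one-dimensional equations (Gassiat and Gess \cite{GG}). The stochastic De Giorgi--Nash--Moser theory allows measurable diffusion matrices but requires uniform parabolicity. In that setting Hsu, Wang and Wang \cite{HWW} proved H\"older continuity without gradient noise, and Dareiotis and Gerencs\'er \cite{DG17} proved almost sure continuity at each \emph{fixed} point with gradient noise. Agresti, Sauerbrey and Veraar \cite{ASV} proved H\"older continuity for smooth linear transport noise, which they remove by a stochastic flow. To our knowledge, it has remained open whether Theorems \ref{cl1} and \ref{cl2} hold under nonlinear noise.

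We answer this question as follows.
\begin{itemize}
\item[(i)] Continuity holds as soon as $b$ is locally square integrable in $u$, with no relation between $b$ and $\Phi$ (Theorem \ref{thm cont}). This covers the Stefan problem and \eqref{model} for all $m>0$, $q>1/2$.
\item[(ii)] H\"older continuity holds if $\Phi'(u)\asymp|u|^{m-1}$ and $|b|^2+|\nabla_xb|^2\lesssim |u|^{m-1}$ (Theorem \ref{thm holder}). For \eqref{model} this means $q\ge(m+1)/2$, or no gradient noise. The coefficient $G$ need only be locally bounded.
\item[(iii)] H\"older continuity fails for \eqref{model} whenever $1/2<q<(m+1)/2$ and $q\ne1$ (Theorem \ref{thm counter}).
\end{itemize}
In particular, for $m>1$, $m\neq2$, bounded solutions of the generalized Dean--Kawasaki equation are continuous but need not be H\"older continuous. The endpoint $q=1/2$, which includes the classical Dean--Kawasaki equation, is not covered.

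Our iteration resembles the method of Qiu and Tang \cite{QT} for the maximum principle of \emph{backward} SPDEs. They apply It\^o's formula to truncations of the solution, retain only the resulting energy inequalities, and run De Giorgi's iteration on a deterministic sequence that controls the truncated energies uniformly in the sample. They also remark that the scheme is suited to degenerate equations, and that bounds uniform in the sample are impossible for forward equations. We show that enough of this uniformity survives. On each cylinder the iteration works with deterministic constants, outside an exceptional event. Exceptional cylinders may occur at all scales, but martingales that live on different time scales are almost orthogonal. Consequently, around \emph{every} point, at least half of the scales are not exceptional. Martingale tail bounds were used within a single De Giorgi iteration in \cite{HWW,DG17}. The two alternatives and the intrinsic scaling used below are due to DiBenedetto and Friedman \cite{DiB,DF}, and the logarithmic estimate goes back to Moser \cite{Moser}.

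Section 2 contains the assumptions and the notion of solution. Section 3 collects auxiliary results, including the almost orthogonality lemma. In Section 4 we reduce the oscillation on one cylinder. The continuity theorems and local boundedness are proved in Section 5, and the counterexample is constructed in Section 6.

\section{Preliminaries}

Let $(\Omega,\sF,\{\sF_t\},\bP)$ be a filtered probability space satisfying the usual conditions, and let $W=(W^k)_{k\ge1}$ be independent $\{\sF_t\}$-Brownian motions. We write $|\cdot|$ for Euclidean and $\ell^2$ norms and for Lebesgue measure. Set
$$B_r:=\{x\in\bR^n:|x|<r\},\qquad Q_r:=(-r^2,0]\times B_r,\qquad \widehat Q:=(-1,0]\times B_2 .$$
A function is called continuous if it agrees almost everywhere with a continuous one. The symbol $[\,\cdot\,]_{\alpha;Q'}$ denotes the $\alpha$-H\"older seminorm in $(t,x)\in Q'$. The following two assumptions are always in force.

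\medskip
$(\cA1)$ {\it $\Phi$ is continuous and nondecreasing. There is a compact interval $Z$, possibly a single point, such that $\Phi\in C^1(\bR\setminus Z)$ and $\Phi'>0$ on $\bR\setminus Z$.}

\medskip
$(\cA2)$ {\it The Borel function $b:\cO\times\bR\to\ell^2(\bR^n)$ is $C^1$ in $x$, both $b$ and $\nabla_xb$ are continuous on $\cO\times(\bR\setminus Z)$, and
$$|b(x,\xi)|+|\nabla_xb(x,\xi)|\le\beta(\xi)$$
for some $\beta\in L^2_{\rm loc}(\bR)$ which is locally bounded on $\bR\setminus Z$. The fields $F$, $f$, $g$ are predictable, with values in $\bR^n$, $\bR$, $\ell^2$.}

\medskip
The next two will be used for H\"older continuity and for boundedness, respectively.

\medskip
$(\cA3)_M$ {\it $Z=\{0\}$, and there are $m>0$ and $L\ge1$ such that for $0<|\xi|\le M$,
$$L^{-1}|\xi|^{m-1}\le\Phi'(\xi)\le L|\xi|^{m-1},\qquad \beta^2(\xi)\le L|\xi|^{m-1}.$$}

$(\cA4)$ {\it There is $L\ge2$ such that $Z\subset(-L,L)$, $|F|+|f|+|g|\le L(1+|u|)^L$, and
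$$|\xi|^{-L}\le\Phi'(\xi)\le|\xi|^L,\qquad\beta(\xi)\le|\xi|^L\qquad\text{for }|\xi|\ge L.$$}

For $Z=[z_-,z_+]$ put $\pi(\xi):=(\xi-z_+)^+-(z_--\xi)^+$. Let $\cS$ be the set of convex $S\in C^2(\bR)$ such that $S''$ has compact support in $\bR\setminus Z$. For $S\in\cS$ and a function $\psi(x,\xi)$, define
$$\Phi_S(\xi):=\int_0^\xi S'\,d\Phi,\qquad[\psi]_S(x,\xi):=\int_0^\xi S'(\eta)\psi(x,\eta)\,d\eta .$$

\begin{defn}\label{def sol}
A predictable field $u$ is an entropy solution of \eqref{eq} if the following holds for all $S\in\cS$ and $0\le\zeta\in C_c^\infty(\cO)$. Almost surely, $S'(u)\in L^2(0,T;H^1_{\rm loc}(\cO))$ and, for all $s<t$ outside a null set of times,
\begin{equation}\label{ent}
\begin{split}
&\int S(u(t))\zeta-\int S(u(s))\zeta+\int_s^t\!\!\int\zeta S''(u)\Phi'(u)|\nabla u|^2\\
&\le\int_s^t\!\!\int\Bigl(\Phi_S(u)\Delta\zeta+[a]_S:\nabla^2\zeta+[\dv_xa]_S\cdot\nabla\zeta+S'(u)(f\zeta-F\cdot\nabla\zeta)\Bigr)\\
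&\quad+\int_s^t\!\!\int\zeta S''(u)\Bigl((g^kb^k-F)\cdot\nabla u+\tfrac12|g|^2\Bigr)+\int_s^th^k\,dW^k,
\end{split}
\end{equation}
where the coefficients are evaluated at $(x,u)$ and
\begin{equation}\label{h}
h^k:=\int\Bigl(S'(u)g^k\zeta-[b^k]_S\cdot\nabla\zeta-[\dv_xb^k]_S\,\zeta\Bigr)\,dx .
\end{equation}
All Lebesgue integrals, and $\int_0^T|h|^2dt$, are required to converge almost surely.
\end{defn}

The condition on $S'(u)$ defines $\nabla u$ on $\{u\notin Z\}$, which is all that \eqref{ent} needs. Integration by parts shows that the lower limit $0$ in $\Phi_S$ and $[\,\cdot\,]_S$ can be replaced by any constant. Since \eqref{ent} says that a certain function of time is nonincreasing, we may also use test functions $\zeta=\psi(t)\varphi(x)\ge0$, adding $\iint S(u)\partial_t\zeta$ on the right.

\begin{rmk}
Inequality \eqref{ent} is It\^o's formula for $\int S(u)\zeta$, in the form that survives a vanishing viscosity limit. Up to the chain rule, it is the entropy inequality of \cite{DGG,DG20}, restricted to fewer entropies. It corresponds to the test function $\zeta(x)S'(\xi)$ in the kinetic formulation of \cite{FG}. A Stratonovich term $\dv\sigma^k(x,u)\circ dW^k$ is put in the form \eqref{eq} by setting
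$$b^k=\partial_\xi\sigma^k,\qquad g^k=(\dv_x\sigma^k)(x,u),\qquad F=\tfrac12g^kb^k(x,u).$$
For \eqref{model} with $(e^k)\in C^1_b(\cO;\ell^2(\bR^n))$, this gives $\beta=C|\xi|^{q-1}$ and $|F|\le C|u|^{2q-1}$. Thus $(\cA2)$ holds for $q>1/2$.
\end{rmk}

\section{Auxiliary results}

The letters $C$ and $c$ denote positive constants whose values may change. We first recall the numerical lemma behind De Giorgi's iteration (see \cite[Chapter II, Lemma 5.6]{LSU} or \cite{QT}).

\begin{lem}\label{lem it}
Let $0\le y_{j+1}\le C_0A^jy_j^{1+\gamma}$, where $C_0,\gamma>0$ and $A>1$. If $0\le y_0\le C_0^{-1/\gamma}A^{-1/\gamma^2}$, then $y_j\to0$.
\end{lem}

The next lemma follows by a change of variables in \eqref{ent}.

\begin{lem}\label{lem scale}
Let $u$ be an entropy solution, $0<r\le1$, $\tau>0$, $\xi_0\in\bR$ and $\ell\ne0$. Then
$$\tilde u(s,y):=\ell^{-1}\bigl(u(t_0+\tau s,x_0+ry)-\xi_0\bigr),\qquad -1<s\le0,$$
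is an entropy solution of an equation of the form \eqref{eq}. It is driven by the Brownian motions $\tau^{-1/2}(W_{t_0+\tau s}-W_{t_0-\tau})$, and
$$\tilde\Phi(\xi)=\frac{\tau}{r^2\ell}\Phi(\xi_0+\ell\xi),\quad\tilde\beta(\xi)=\frac{\sqrt\tau}{r}\beta(\xi_0+\ell\xi),\quad(\tilde F,\tilde f,\tilde g)=\Bigl(\frac{\tau F}{r\ell},\frac{\tau f}{\ell},\frac{\sqrt\tau g}{\ell}\Bigr).$$
\end{lem}

We now describe the event on which the noise is harmless.

\begin{defn}
Let $I$ be a deterministic time interval, rescaled to $(-1,0]$ as above, and denote the rescaled Brownian motions again by $W$. A \emph{list} on $I$ is a finite or infinite sequence $(h_i,d_i)_{i\ge1}$. Here $d_i>0$ is a deterministic number and $h_i$ is a predictable process with paths in $L^2(-1,0;\ell^2)$. The list is \emph{$K$-tame} on the event where, for every $i$,
$$\|h_i\|_{L^4(-1,0)}\le d_i\quad\Longrightarrow\quad\sup_{-1\le t\le0}\Bigl|\int_{-1}^th_i^k\,dW^k\Bigr|\le K\,i\,d_i .$$
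\end{defn}

In the following lemma the intervals may be nested, and no independence is assumed.

\begin{lem}\label{lem orth}
Let $K\ge1$, and let a list be given on each of the intervals $I_1,\dots,I_N$, where $|I_{l+1}|\le|I_l|/2$. The probability that none of these lists is $K$-tame is at most $e^{(8-K)N}$.
\end{lem}

\begin{proof}
For each $l$ fix an index $i_l$ and a sign. Take the process $\pm h_{i_l}/d_{i_l}$ from the $l$-th list. Set it to zero as soon as its running $L^4$ norm exceeds $1$ or its stochastic integral reaches $Ki_l$. In the original time variable, the stopped integral is $M_l=\int H_l^k\,dW^k$, where $H_l$ vanishes outside $I_l$ and $\|H_l\|_{L^4}\le|I_l|^{-1/4}$. For $j\le l$, H\"older's inequality gives
$$\int|H_j||H_l|\,dt\le|I_j|^{-1/4}|I_l|^{-1/4}|I_l|^{1/2}\le2^{-(l-j)/4}.$$
Hence the quadratic variation of $M:=\sum_lM_l$ is at most $12N$, and $E\,e^{M_T}\le e^{6N}$.

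If no list is $K$-tame, then $M_T=K\sum_li_l$ for some choice of indices and signs. By Chebyshev's inequality, the probability of this is at most
$$e^{6N}\Bigl(2\sum_{i\ge1}e^{-Ki}\Bigr)^N\le e^{(8-K)N}.\qedhere$$
\end{proof}

\begin{cor}\label{cor tree}
Consider a deterministic rooted tree in which each node has at most $n_0$ children. Suppose that each node carries an interval and a list on it, and that the interval of a child is at most half as long as that of its parent. Assume
\begin{equation}\label{Kn}
2n_0e^{(8-K)/2}\le1/4 .
\end{equation}
Then there is a random integer $N_*$ with $E\,2^{N_*}\le C$ such that, for all $N\ge N_*$, every path of $N$ nodes from the root contains at least $N/2$ nodes whose lists are $K$-tame.
\end{cor}

\begin{proof}
There are at most $n_0^N$ such paths, and each has $2^N$ subsets. By Lemma \ref{lem orth}, the assertion fails for a given $N$ with probability at most $(2n_0)^Ne^{(8-K)N/2}\le4^{-N}$. Let $N_*-1$ be the last $N$ for which it fails, or $0$ if there is none. Then $\bP(N_*>N)\le2\cdot4^{-N}$.
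\end{proof}

\section{Reduction of the oscillation}

In this section $u$ is an entropy solution in rescaled variables, and all lists are on $(-1,0]$. For $\Lambda\ge1$ and a compact interval $J\supset[0,1]$, we say that the equation is \emph{$(J,\Lambda)$-normalized} if $Z\cap[0,1]=\emptyset$ and
$$\Lambda^{-1}\le\Phi'\le\Lambda\ \text{ and }\ \beta^2\le\Lambda\ \text{ on }[0,1],\qquad|J|\le\Lambda,\qquad\int_J\bigl(d\Phi+\beta^2d\xi\bigr)\le\Lambda .$$
Parabolicity is thus required only at the levels in $[0,1]$. Constants $C,c$ in this section depend only on $n$ and $\Lambda$.

\begin{prop}\label{prop osc}
Let the equation be $(J,\Lambda)$-normalized with $\max J=1$, and let $K\ge1$. There are numbers $\rho=cK^{-8n-10}\le1$ and $\delta=\delta(n,\Lambda,K)\in(0,1/4)$, and a list, such that the following holds almost surely on the event that the list is $K$-tame. If
$$u\in J\quad\text{and}\quad|F|+|f|+|g|\le\delta\qquad\text{a.e. in }\widehat Q,$$
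then $u\ge0$ a.e.\ in $Q_{\rho/2}$, or $u\le1-\delta$ a.e.\ in $Q_{\rho/2}$.
\end{prop}

\begin{rmk}
It is essential that $\rho$ is only polynomially small in $K$, since this will allow us to satisfy \eqref{Kn}. The dependence of $\delta$ on $K$ does not matter.
\end{rmk}

The proof relies on two lemmas.

\begin{lem}\label{lem dg}
Let the equation be $(J,\Lambda)$-normalized and $K\ge1$. There are a number $\nu(K)=cK^{-16n-20}$ and a list such that the following holds almost surely on the event that the list is $K$-tame. If $u\le\max J$ and $|F|+|f|+|g|\le1$ a.e.\ in $Q_1$, and
$$|\{u>0\}\cap Q_1|\le\nu(K),$$
then $u\le1$ a.e.\ in $Q_{1/2}$.
\end{lem}

\begin{proof}
\textbf{Step 1.} For $j\ge0$ put $k_j:=1-2^{-j}$, $r_j:=\frac12+2^{-j-1}$ and
$$A_j(t):=|\{x:(t,x)\in Q_{r_j},\ u(t,x)>k_j\}|,\qquad Y_j:=\|A_j\|_{L^4(-1,0)}.$$
Fix a convex $S_*\in C^2(\bR)$ with $S_*=0$ on $(-\infty,0]$ and $S_*'=1$ on $[1,\infty)$, and let
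$$S_j(\xi):=2^{-j-1}S_*\bigl(2^{j+1}(\xi-k_j)\bigr).$$
Then $S_j''$ is supported in $[k_j,k_{j+1}]$, $S_j''\le C2^j$, and $S_j\ge c2^{-j}$ on $[k_{j+1},\infty)$. Let $0\le\zeta_j\le1$ be a product cut-off function which equals $1$ on $Q_{r_{j+1}}$ and vanishes outside $Q_{r_j}$ and near its bottom and lateral boundary. We choose it so that $|\nabla\zeta_j|^2+|\nabla^2\zeta_j|+|\partial_t\zeta_j|\le C4^j$. Let $h_j$ be the process \eqref{h} for $(S_j,\zeta_j)$, and let $M_j$ be its stochastic integral.

The function $S_j(u)$ and all the primitives in \eqref{ent} and \eqref{h} are bounded by $C1_{\{u>k_j\}}$. This uses only the bounds on $|J|$ and $\int_J(d\Phi+\beta^2d\xi)$. In particular,
\begin{equation}\label{hj}
\|h_j\|_{L^4}\le C_12^jY_j .
\end{equation}
On the support of $S_j''$ we have $\Phi'\ge\Lambda^{-1}$ and $|g^kb^k-F|\le C$. Young's inequality therefore absorbs the term of \eqref{ent} which is linear in $\nabla u$, and we obtain
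\begin{equation}\label{energy}
\esssup_t\int S_j(u)\zeta_j+\iint\zeta_jS_j''(u)|\nabla u|^2\le CE_j,\qquad E_j:=4^jY_j+\sup_t|M_j(t)| .
\end{equation}

\textbf{Step 2.} By \eqref{energy}, $\esssup_tA_{j+1}\le C2^jE_j$ and $\iint|\nabla(\zeta_jS_j'(u))|^2\le C2^jE_j$. The function $\zeta_jS_j'(u)$ equals $1$ on the set measured by $A_{j+1}$. The embedding $H_0^1(B_1)\subset L^{2(n+1)/n}(B_1)$ then gives
$$\int_{-1}^0A_{j+1}^{n/(n+1)}\,dt\le C2^jE_j .$$
Multiplying this by the bound for $(\esssup_tA_{j+1})^{4-n/(n+1)}$, we find
\begin{equation}\label{gain}
Y_{j+1}\le(C2^jE_j)^{1+\gamma},\qquad\gamma:=\frac1{4(n+1)} .
\end{equation}

\textbf{Step 3.} Define a deterministic sequence by
$$y_0:=c_0K^{-4n-5},\qquad y_{j+1}:=(C_2K8^jy_j)^{1+\gamma},$$
and take $(h_j,C_12^jy_j)$ as the $(j+1)$-th entry of the list. Suppose that the list is $K$-tame and $Y_j\le y_j$. By \eqref{hj}, $\sup|M_j|\le K(j+1)C_12^jy_j$, so that $E_j\le CK4^jy_j$. For a suitable $C_2$, \eqref{gain} now gives $Y_{j+1}\le y_{j+1}$.

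Since $(1+\gamma)/\gamma=4n+5$, Lemma \ref{lem it} shows that $y_j\to0$ if $c_0$ is small. Finally, $Y_0^4\le|B_1|^3|\{u>0\}\cap Q_1|$, so $Y_0\le y_0$ provided $\nu(K)\le y_0^4/|B_1|^3$. Hence $Y_j\to0$, which proves the lemma.
\end{proof}

\begin{lem}\label{lem log}
Let the equation be $(J,\Lambda)$-normalized, $K\ge1$, $\nu,\eps>0$ and $\rho\in(0,1)$. There are $\delta=\delta(n,\Lambda,K,\nu,\eps)\in(0,1/4)$ and a list with two entries such that the following holds almost surely on the event that the list is $K$-tame. If $u\le1$ and $|F|+|f|+|g|\le\delta$ a.e.\ in $\widehat Q$, and
\begin{equation}\label{meas}
\bigl|\{u\le1/2\}\cap\bigl((-1,-\rho^2)\times B_1\bigr)\bigr|\ge\nu,
\end{equation}
then $|\{u>1-2\delta\}\cap Q_\rho|\le\eps$.
\end{lem}

\begin{proof}
Write $\delta=e^{-\lambda}$, with $\lambda$ large. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[\frac34,\infty)$. Choose $S\in\cS$ such that
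$$S(\xi)=\frac1\lambda\int_0^\xi\frac{\chi(\eta)}{1+\delta-\eta}\,d\eta\qquad\text{for }\xi\le1 .$$
Then $S(1-2\delta)\ge1/2$, and on $(-\infty,1]$ we have
$$0\le S\le1,\qquad\delta S'+\delta^2S''\le C/\lambda,\qquad S''\ge\lambda(S')^2 .$$
Let $\zeta=\varphi^2$, where $\varphi\in C_c^\infty(B_2)$ is radial, nonincreasing, and equal to $1$ on $B_1$. Put $w:=S(u)$ and $\bar w(t):=\int w\zeta/\int\zeta$. Let $h$ be given by \eqref{h}, and let $M$ be its stochastic integral.

Only the levels in $[\frac12,1]$ contribute to \eqref{ent}, so we may apply the chain rule. The first three terms on the right of \eqref{ent} add up to $-\iint(\Phi'(u)\nabla w+a\nabla w)\cdot\nabla\zeta$. Young's inequality then gives, for $s<t$ outside a null set,
\begin{equation}\label{logineq}
\bar w(t)-\bar w(s)+c\lambda\int_s^t\!\!\int\zeta|\nabla w|^2\le\frac C\lambda+C\sup|M| .
\end{equation}
Similarly, $h^k=\int(b^k\cdot\nabla w+S'(u)g^k)\zeta$. From \eqref{h} and from this formula, respectively,
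\begin{equation}\label{twoh}
|h|\le C_3,\qquad|h|^2\le C\int\zeta|\nabla w|^2+C\lambda^{-2}.
\end{equation}

Take $(h,C_3)$ as the first entry of the list. Tameness yields $\sup|M|\le KC_3$, and \eqref{logineq} gives
\begin{equation}\label{grad}
\iint\zeta|\nabla w|^2\le CK/\lambda .
\end{equation}
Together, the two bounds in \eqref{twoh} now show that $\|h\|_{L^4}^4\le C_4K/\lambda$. Take $(h,(C_4K/\lambda)^{1/4})$ as the second entry. Tameness improves the bound on $M$ to
\begin{equation}\label{smallM}
\sup|M|\le2K(C_4K/\lambda)^{1/4}.
\end{equation}

By \eqref{grad} and the Poincar\'e inequality with the radial weight $\zeta$ (see \cite{Moser}), we have $\iint\zeta|w-\bar w|^2\le CK/\lambda$. Since $w=0$ on the set in \eqref{meas}, it follows that $\bar w(s)^2\le CK/(\lambda\nu)$ for a set of times $s<-\rho^2$ of positive measure. By \eqref{logineq} and \eqref{smallM}, $\bar w$ is bounded on $(-\rho^2,0)$ by a deterministic quantity which tends to zero as $\lambda\to\infty$. The same is then true of
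$$|\{u>1-2\delta\}\cap Q_\rho|\le4\iint_{Q_\rho}w^2 .$$
It remains to take $\lambda$ large enough.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{prop osc}}]
Let $\nu(\cdot)$ be given by Lemma \ref{lem dg} with $4\Lambda$ in place of $\Lambda$. We may assume $\nu(\cdot)\le|B_1|$. Put
$$\nu_1:=\nu(3K),\qquad\rho^2:=\frac{\nu_1}{2|B_1|},\qquad\nu_2:=\nu(3K\rho^{-1/2}).$$
We use three lists:
\begin{itemize}
\item[(a)] that of Lemma \ref{lem dg} for $v_1:=1-2u$, with constant $3K$;
\item[(b)] that of Lemma \ref{lem log} with constant $3K$, $\nu=\nu_1/2$ and $\eps=\nu_2\rho^{n+2}$, which also fixes $\delta$;
\item[(c)] that of Lemma \ref{lem dg} for $v_2(s,y):=\delta^{-1}\bigl(u(\rho^2s,\rho y)-1+2\delta\bigr)$, with constant $3K\rho^{-1/2}$.
\end{itemize}
By Lemma \ref{lem scale}, the equations for $v_1$ and $v_2$ are $(1-2J,4\Lambda)$- and $([0,2],4\Lambda)$-normalized. Under our hypothesis their free terms are bounded by $1$.

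Rewrite each entry $(h,d)$ of (c) in the time variable of $u$, as $(\rho^{-1}h(t/\rho^2)1_{\{t>-\rho^2\}},\rho^{-1/2}d)$. Then interleave the three lists, so that the $i$-th entry of each receives an index at most $3i$. If the merged list is $K$-tame, then (a), (b) and (c) are tame with the stated constants.

If $|\{u<1/2\}\cap Q_1|\le\nu_1$, then Lemma \ref{lem dg} for $v_1$ gives $u\ge0$ in $Q_{1/2}$. Otherwise, by the choice of $\rho$, \eqref{meas} holds with $\nu=\nu_1/2$. Lemma \ref{lem log} gives $|\{v_2>0\}\cap Q_1|\le\nu_2$, and Lemma \ref{lem dg} for $v_2$ gives $u\le1-\delta$ in $Q_{\rho/2}$.
\end{proof}

\section{The continuity theorems}

\subsection{Locally bounded solutions}

\begin{thm}\label{thm cont}
Let $(\cA1)$ and $(\cA2)$ hold. Let $u$ be an entropy solution of \eqref{eq} such that $u,F,f,g$ are almost surely locally bounded in $Q$. Then $\pi(u)$ is almost surely continuous in $Q$. In particular, $u$ is continuous if $Z$ is a point, and $\Phi(u)$ is continuous if $\Phi$ is constant on $Z$.
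\end{thm}

For open sets $Q'\Subset Q''\Subset Q$ and $M\ge1$, put
$$\Omega_M:=\{|u|+|F|+|f|+|g|\le M\text{ a.e. in }Q''\}.$$

\begin{thm}\label{thm holder}
Let $(\cA1)$, $(\cA2)$ and $(\cA3)_M$ hold. There is $\alpha=\alpha(n,m,L)>0$ such that every entropy solution of \eqref{eq} satisfies
$$E\bigl[1_{\Omega_M}[u]_{\alpha;Q'}\bigr]\le C(n,m,L,M,Q',Q'').$$
\end{thm}

\begin{rmk}
If $(\cA3)_M$ holds for every $M$, then the solutions in Theorem \ref{thm cont} are almost surely locally H\"older continuous. The exponent is deterministic when $m$ and $L$ do not depend on $M$. This is the case for \eqref{model} if $q=(m+1)/2$ or $e^k\equiv0$. By interpolation with the bound $|u|\le M$, the variable $1_{\Omega_M}[u]_{\alpha/p;Q'}$ has a finite $p$-th moment for every $p\ge1$.
\end{rmk}

\begin{proof}[{\bf Proof of Theorems \ref{thm cont} and \ref{thm holder}}]
It suffices to work on $\Omega_M$ for fixed $M$, $Q'$ and $Q''$. The range of $u$ on a cylinder is not known at the initial time of that cylinder. We therefore build a deterministic tree of all the cylinders and ranges that may be needed.

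\textbf{Step 1. Normalization.} To a nondegenerate compact interval $J\subset[-M,M]$ we attach numbers $\xi_0\in J$, $\ell\ne0$ and $D>0$, such that $\xi_0+\ell$ is an endpoint of $J$ and $|\ell|\le|J|/4$.

For Theorem \ref{thm holder}, let $\mu:=\max_J|\xi|$. Take $\xi_0+\ell$ to be an endpoint of modulus $\mu$, and set
$$|\ell|:=|J|/4,\qquad D:=\mu^{m-1},\qquad\bar m:=|m-1| .$$
Between $\xi_0$ and $\xi_0+\ell$ we have $\mu/2\le|\xi|\le\mu$. Also, the mean of $|\xi|^{m-1}$ over $J$ is at most $C(m)\mu^{m-1}$, as one sees by treating the cases $|J|\le\mu/2$ and $|J|>\mu/2$ separately.

For Theorem \ref{thm cont}, fix $\eta>0$ and set $|\ell|:=\eta$, $D:=1$, $\bar m:=0$. Call $J$ \emph{short} if $|\pi(J)|\le4\eta$. Short intervals need no normalization. Any other $J$ has an endpoint at distance more than $2\eta$ from $Z$, and we take this endpoint as $\xi_0+\ell$. In the proof of Theorem \ref{thm holder} no interval is called short.

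A \emph{box} is a quadruple $(t_0,x_0,r,J)$ with $r\le1$. We rescale it by Lemma \ref{lem scale} with $\tau:=r^2/D$. Its \emph{cylinder} and its \emph{core} are the sets corresponding to $\widehat Q$ and $Q_{\rho/4}$. If $J$ is not short, the rescaled equation is $(\tilde J,\Lambda)$-normalized, where $\tilde J:=(J-\xi_0)/\ell$ has maximum $1$. For Theorem \ref{thm holder}, $\Lambda=\Lambda(m,L)$. For Theorem \ref{thm cont}, $\Lambda$ depends only on $\Phi,\beta,Z,M,\eta$.

Let $K$ be a constant to be fixed below, and let $\rho,\delta$ be given by Proposition \ref{prop osc}. Each box carries the list from that proposition, or the empty list if $J$ is short.

\textbf{Step 2. The tree.} Put $\vartheta:=2^{-\bar m-4}\rho$. The children of a box have radius $\vartheta r$. Their interval $J'$ is either $J$, or $J$ with a piece of length $\delta|\ell|$ removed at one of its two ends. If $J$ is short, only $J'=J$ is used. In all cases
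$$|\ell'|\ge|\ell|/2,\qquad2^{-\bar m}\le D'/D\le2^{\bar m}.$$
For each choice of $J'$, select at most $C(n,\bar m)\vartheta^{-n-2}$ points $(t_0',x_0')$ in the core of the parent, so that the cores of the resulting children cover that core. In the variables of the parent, the cylinder of a child has duration at most $\rho^2/256$ and radius at most $\rho/8$. It therefore lies in $Q_{\rho/2}$.

The number of children is at most $n_0=C\rho^{-n-2}$, which is polynomial in $K$. Hence we can fix $K=K(n,\Lambda,\bar m)$ so that \eqref{Kn} holds.

As roots, take finitely many boxes with $J=[-M,M]$ and a common radius $r_0$, whose cores cover $Q'$ and whose cylinders lie in $Q''$. On $\Omega_M$, the rescaled free terms of a box satisfy
$$|\tilde F|+|\tilde f|+|\tilde g|\le Mr\,(D^{-1}+D^{-1/2})/|\ell| .$$
From a parent to a child, the right-hand side is multiplied by at most $2^{1+\bar m}\vartheta\le1$. So it is at most $\delta$ for all boxes if $r_0$ is small. Let $N_*$ be the largest of the integers given by Corollary \ref{cor tree} for the different roots.

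\textbf{Step 3. Following a point.} Fix a sample in $\Omega_M$, outside a null set, and a point $z\in Q'$. We choose a path of boxes, with intervals $J_0\supset J_1\supset\cdots$, such that $z$ lies in each core and $u\in J_N$ a.e.\ in the $N$-th cylinder.

Start from a root whose core contains $z$. Suppose that the list of the $N$-th box is $K$-tame and that $J_N$ is not short. By Proposition \ref{prop osc}, on the set corresponding to $Q_{\rho/2}$ the solution takes values in one of the two shortened intervals. Take that interval as $J_{N+1}$. In all other cases take $J_{N+1}=J_N$. Then pick a child with interval $J_{N+1}$ whose core contains $z$. For $N\ge N_*$, at least $N/2$ of the first $N$ boxes of this path have $K$-tame lists.

Put $\vartheta_1:=2^{-\bar m}\vartheta^2$. The $N$-th cylinder contains every point $z'$ which is not later than $z$ and satisfies $|z-z'|\le c\vartheta_1^N$, where $c$ depends only on the roots. The tree is countable. Hence, after removing one null set from $Q'$, we have for all such pairs
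\begin{equation}\label{pair}
u(z),\ u(z')\in J_N .
\end{equation}

\textbf{Step 4. Conclusion.} For Theorem \ref{thm cont}, take $N\ge N_*$ with $N\delta\eta>4M$. Then $J_N$ is short, since otherwise a total length greater than $2M$ would have been removed. By \eqref{pair}, $|\pi(u(z))-\pi(u(z'))|\le4\eta$ whenever $|z-z'|\le c\vartheta_1^N$. Taking $\eta=1,\frac12,\frac13,\dots$, we see that $\pi(u)$ is uniformly continuous on a subset of $Q'$ of full measure.

For Theorem \ref{thm holder}, put $\lambda_0:=(1-\delta/4)^{1/2}\in(\frac12,1)$. Then $|J_N|\le2M\lambda_0^N$ for $N\ge N_*$, and so $|J_N|\le2M\,2^{N_*}\lambda_0^N$ for all $N$. By \eqref{pair},
$$[u]_{\alpha;Q'}\le C\,2^{N_*},\qquad\alpha:=\frac{\log\lambda_0}{\log\vartheta_1}.$$
The exponent depends only on $n,m,L$. Taking expectations completes the proof.
\end{proof}

\subsection{Boundedness}

The same iteration reduces the boundedness hypothesis to integrability. For supremum estimates by Moser's method, see \cite{DG19}.

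\begin{prop}\label{prop bdd}
Let $(\cA1)$, $(\cA2)$ and $(\cA4)$ hold. If an entropy solution belongs almost surely to $L^p_{\rm loc}(Q)$ for all $p<\infty$, then it is almost surely locally bounded.
\end{prop}

\begin{proof}
By scaling and symmetry, it suffices to bound $u$ from above on $Q_{1/2}$ when $u\in L^p(Q_1)$ for all $p$. For an integer $R\ge L$, apply Steps 1 and 2 of the proof of Lemma \ref{lem dg} to $v:=(u-R)/R$, with the same notation. The exponents $p_0,p_1,p_2$ below do not depend on $R$ or $j$.

On $\{v>k_j\}$ we have $u>R$. After Young's inequality, the Lebesgue integrals on the right of \eqref{ent}, as well as $\|h_j\|_{L^4}$, are therefore bounded by
$$C4^j\Bigl\|\int|u|^{p_0}1_{\{v>k_j\}\cap Q_{r_j}}\,dx\Bigr\|_{L^4(-1,0)}\le\Theta\,4^jY_j^{1-\gamma/2}.$$
Here we used H\"older's inequality, and $\Theta$ is a finite random variable independent of $R$ and $j$. On the support of $S_j''$, the diffusivity is at least $(2R)^{-L}$.

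Define $y_0:=R^{-p_2}$ and $y_{j+1}:=\bigl(R^{p_1}16^jy_j^{1-\gamma/2}\bigr)^{1+\gamma}$, and take the list with entries $(h_j,R4^jy_j^{1-\gamma/2})$. If $p_1$ is large, $R\ge\Theta$ and the list is $R$-tame, then $Y_j\le y_j$ implies $Y_{j+1}\le y_{j+1}$, as before. Since $(1-\gamma/2)(1+\gamma)>1$, Lemma \ref{lem it} gives $y_j\to0$ if $p_2$ is large.

Almost surely, for all large $R$ the list is $R$-tame, by Lemma \ref{lem orth} with $N=1$ and the Borel--Cantelli lemma. Also $Y_0\le R^{-p_2}$ for large $R$, by Chebyshev's inequality. For such $R$ we obtain $u\le2R$ in $Q_{1/2}$.
\end{proof}

\begin{cor}\label{cor torus}
Let $\cO=\mathbb T^n$, and let $(\cA1)$, $(\cA2)$ and $(\cA4)$ hold. Assume that $|f|+|g|\le L(1+|u|)$, and that $|g^kb^k-F|^2\le L\Phi'(u)u^2$ where $|u|\ge L$. Let $u$ be an entropy solution for which \eqref{ent} also holds with $s=0$, where $u(0)\in L^\infty(\Omega\times\mathbb T^n)$. Then $u$ is almost surely locally bounded in $Q$, and $\pi(u)$ is continuous there. If $(\cA3)_M$ holds for every $M$, then $u$ is almost surely locally H\"older continuous.
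\end{cor}

\begin{proof}
Let $p\ge3$. Let $\chi\in C_c(\bR)$ be even and nonincreasing on $[0,\infty)$, with $\chi(0)=1$. Define $S\in\cS$ by $S(0)=S'(0)=0$ and $S''(\xi)=((|\xi|-L)^+)^{p-2}\chi(\xi/R)$. Then $(1+|\xi|)|S'|+(1+\xi^2)S''\le C(1+S)$, uniformly in $R$. With $\zeta=1$, \eqref{ent} and Young's inequality give
$$\int S(u(t))\le\int S(u(0))+C\int_0^t\Bigl(1+\int S(u)\Bigr)ds+\int_0^th^k\,dW^k .$$
By localization and Gronwall's inequality, $E\iint S(u)\le C$. Letting $R\to\infty$, we find $u\in L^p(\Omega\times Q)$. Now apply Proposition \ref{prop bdd} and Theorems \ref{thm cont} and \ref{thm holder}.
\end{proof}

For \eqref{model} with $G$ of linear growth, the corollary applies for all $m>0$ and $q>1/2$ if $\dv e^k=0$. For general $e^k$ it applies when $m\ge1$ and $1/2<q\le1$.

\section{Failure of H\"older continuity below the threshold}

Consider on the real line the equation
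\begin{equation}\label{1d}
du=\partial_x^2(u^m)\,dt+\partial_x(u^q)\circ dW_t,\qquad u(0,x)=u_0(x):=(x^+\wedge1)^{1/q}.
\end{equation}
This is \eqref{eq} with $\Phi(\xi)=|\xi|^{m-1}\xi$, $b=\sigma'$, $\sigma(\xi):=|\xi|^{q-1}\xi$ and $F=f=g=0$.

\begin{thm}\label{thm counter}
Let $q>1/2$, $q\ne1$ and $\kappa:=m+1-2q>0$. On a suitable filtered probability space, \eqref{1d} has an entropy solution with values in $[0,1]$ which is continuous on $(0,\infty)\times\bR$ and has the following property. Let $t_*$ be the first time at which $B:=\operatorname{sign}(q-1)W$ reaches $1$. Almost surely there is $x_*\in\bR$ such that
$$u(t_*,x_*)=0,\qquad u(t_*,x_*+y)\ge\Bigl(9\log\frac1y\Bigr)^{-9/\kappa}\quad\text{for all small }y>0 .$$
\end{thm}

\begin{rmk}
The proof uses the fact that the noise acts additively on the inverse slope $1/\partial_xu$, viewed as a function of the level. A related mechanism underlies the Lipschitz bounds of \cite{GG}. The transported test functions in Step 1 are borrowed from \cite{LPS,GS}.
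\end{rmk}

\begin{proof}
\textbf{Step 1. Approximation.} For $\eps>0$, let $V$ solve
$$dV=-\frac{2V}{\eps^2-V^2}\,dt-dW,\qquad V_0=0 .$$
Its scale function has derivative $(\eps^2-V^2)^{-2}$, so $V$ never leaves $(-\eps,\eps)$. The process $z:=W+V$ is adapted, has a locally H\"older continuous derivative, and satisfies $|z-W|<\eps$.

For $j\ge1$, let $u_0^j$ be $1/j$ plus the convolution of $u_0$ with the Gaussian density of variance $1/j$. Solve pathwise
$$\partial_tu=\partial_x^2\Phi(u)+\partial_x\sigma(u)\,\dot z,\qquad u(0)=u_0^j .$$
This equation is uniformly parabolic on the range of $u_0^j$. By the classical theory \cite[Chapter V]{LSU} and the maximum principle, it has a unique bounded classical solution. This solution is adapted and smooth in $x$, satisfies $\partial_xu>0$, and has limits $1/j$ and $1+1/j$ at $-\infty$ and $+\infty$.

For $S\in C^2(\bR)$ and a test function $\zeta$, put
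$$\Gamma(t,y):=\int\!\!\int_1^{u(t,x)}S'(\xi)\,\zeta\bigl(x+\sigma'(\xi)(z_t-y)\bigr)\,d\xi\,dx .$$
In $\partial_t\Gamma$, the two terms containing $\dot z$ cancel after an integration by parts. Write $\hat x:=x+\sigma'(\xi)V_t$. It\^o's formula gives
\begin{equation}\label{wz}
\begin{split}
d\Gamma(t,W_t)=\,&\Bigl(\int\!\!\int_1^uS'\bigl(\Phi'+\tfrac12\sigma'^2\bigr)\zeta''(\hat x)\,d\xi\,dx\Bigr)dt-\Bigl(\int\!\!\int_1^uS'\sigma'\zeta'(\hat x)\,d\xi\,dx\Bigr)dW_t\\
&-\Bigl(\int\bigl[S''\zeta(\hat x)+V_tS'\sigma''\zeta'(\hat x)\bigr]_{\xi=u}\,\Phi'(u)|\partial_xu|^2\,dx\Bigr)dt .
\end{split}
\end{equation}
First take $S=\xi^2$ and $\zeta=1/\cosh x$. If $\eps$ is small in terms of $j$, the square bracket is at least $\zeta(x)/2$. Hence
$$E\int_0^j\!\!\int\frac{|\partial_xu|^2}{\cosh x}\,dx\,dt\le C_j,$$
with $C_j$ independent of $\eps$.

Now let $S\in\cS$ and $\zeta\in C_c^\infty(\bR)$. If $V$ is replaced by $0$ throughout, \eqref{wz} becomes \eqref{ent} with equality. By the last estimate, the supremum over $[0,j]$ of the error so made has expectation at most $C(S,\zeta)C_j'\eps$. Choose $\eps=\eps_j\le1/j$ with $C_j'\eps_j\le1/j$, and denote the resulting processes by $z^j$ and $u^j$.

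\textbf{Step 2. Passage to the limit.} The choice $S(\xi)=\xi$ shows that, up to a vanishing error, $\int u^j(t)\zeta$ is an It\^o process with uniformly bounded coefficients. Since the $u^j$ are also bounded and monotone in $x$, their laws are tight in $L^1_{\rm loc}([0,\infty)\times\bR)$.

By Skorokhod's theorem, along a subsequence and on a new space, $(W^j,u^j)\to(W,u)$ almost surely. Here $W$ is a Brownian motion for the filtration generated by $(W,u)$. Moreover, $u^j$ still solves the equation driven by $z^j$, and $z^j\to W$ locally uniformly.

The primitives in \eqref{ent} are continuous on $[0,2]$ because $q>1/2$. So the Lebesgue integrals on the right converge, and the stochastic integrals converge in probability (see \cite[Lemma 2.1]{DGT}). The dissipation equals $\iint\zeta|\partial_x\Psi(u^j)|^2$ with $\Psi'=(S''\Phi')^{1/2}$, and it is lower semicontinuous. It follows that $u$ is an entropy solution. It takes values in $[0,1]$ and is nondecreasing in $x$. By Theorem \ref{thm cont}, it is continuous for $t>0$.

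For $S(\xi)=\xi$, the limit relation is an equality, valid from $s=0$ with datum $u_0$. Translate $\zeta$ to $\pm\infty$ in this equality. All the flux terms tend to zero, since $u(t,\cdot)$ has limits at $\pm\infty$. Thus, almost surely,
\begin{equation}\label{limits}
u(t,-\infty)=0,\qquad u(t,+\infty)=1\qquad\text{for all }t>0 .
\end{equation}

\textbf{Step 3. A barrier for the inverse slope.} By Williams' time reversal theorem \cite[Chapter VII, \S4]{RY}, $(1-B_{t_*-s})_{0\le s\le t_*}$ is a three-dimensional Bessel process started from $0$ and run until its last visit to $1$. By the Dvoretzky--Erd\H os test \cite{DE}, such a process almost surely exceeds $\sqrt s\,(\log s)^{-2}$ for all small $s>0$. Hence there is a random $c_*>0$ such that
\begin{equation}\label{bessel}
1-B_{t_*-s}\ge c_*\sqrt s\,\bigl(1+\log^+(1/s)\bigr)^{-2},\qquad0<s\le t_* .
\end{equation}
From now on the sample is fixed. Let $\theta>0$ be small, depending on the sample, and let $j$ be large, depending also on $\theta$. Put $B^j:=\operatorname{sign}(q-1)z^j$.

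Define $X(t,\xi)$ by $u^j(t,X)=\xi$. Then $\partial_tX=-\sigma'(\xi)\dot z^j-\partial_\xi(\Phi'(\xi)/\partial_\xi X)$. Consequently the positive function $Y(t,\eta):=\theta^{2-q}\partial_\xi X(t,\theta\eta)$, $\eta\in[1,5]$, satisfies
\begin{equation}\label{Y}
\partial_tY+|\sigma''(\eta)|\dot B^j=-\theta^\kappa\,\partial_\eta^2\bigl(\Phi'(\eta)/Y\bigr),\qquad Y(0,\cdot)\le C\theta .
\end{equation}
Set $w:=\theta^{\kappa/9}$ and $s_0:=e^{-1/(4w)}$. For $t\in[0,t_*]$ define
$$H:=t_*-t+s_0,\qquad p:=w^3\sqrt H,\qquad R:=1-B^j_t+\sqrt{s_0}-p,\qquad A:=\frac32-w\log\frac{t_*+s_0}H .$$
For small $\theta$ we have $1\le A\le3/2$ and $w<1/2$.

We claim that $R\ge p$. If $t_*-t\le s_0$, then $2p\le\sqrt{s_0}/2$. If $t_*-t>s_0$, then \eqref{bessel} gives $1-B_t\ge c_*w^2\sqrt{t_*-t}\ge2p$. In both cases the claim follows once $|B^j-B|\le\sqrt{s_0}/2$ on $[0,t_*]$.

Let $\phi(y):=(y^+)^3/(1-y)$ for $y<1$. This is a $C^2$ function with
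$$\phi\le\phi'\le C(1+\phi)^2,\qquad\phi''\le C(1+\phi)^3 .$$
On the region $|\eta-3|<A(t)+w$, define
$$\overline Y(t,\eta):=|\sigma''(\eta)|\,\bigl(R+p\,\phi(y)\bigr),\qquad y:=\frac{|\eta-3|-A}w .$$
Since $\dot p=-p/(2H)$ and $\partial_ty=1/H$, we have
$$\partial_t\overline Y+|\sigma''|\dot B^j=|\sigma''|\frac p{2H}(1-\phi+2\phi')\ge c\,\frac pH(1+\phi).$$
Here $c>0$ because $q\ne1$. Next, write $\Phi'/\overline Y=(\Phi'/|\sigma''|)\,\psi/p$, where $\psi:=(R/p+\phi)^{-1}$. As $R\ge p$,
$$0<\psi\le1,\qquad|\partial_\eta\psi|\le C/w,\qquad-\partial_\eta^2\psi\le C(1+\phi)/w^2 .$$
Using $\theta^\kappa=w^9$ and $p^2=w^6H$, we get
$$-\theta^\kappa\partial_\eta^2(\Phi'/\overline Y)\le\frac{Cw^7}p(1+\phi)=Cw\,\frac pH(1+\phi).$$
So $\overline Y$ is a strict supersolution of \eqref{Y} when $\theta$ is small.

At $t=0$ we have $\overline Y\ge|\sigma''|/2>Y$. On the lateral boundary of the region $\overline Y$ tends to $+\infty$, while $Y$ is bounded. At a first contact point we would have $\partial_tY\ge\partial_t\overline Y$ and $\partial_\eta^2(\Phi'/Y)\ge\partial_\eta^2(\Phi'/\overline Y)$, which contradicts the strict inequality. Hence $Y<\overline Y$ up to time $t_*$.

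\textbf{Step 4. Conclusion.} There is a left neighbourhood of $t_*$, independent of $j$, on which $1-B_t\le\sqrt{s_0}$. There $R\le3\sqrt{s_0}$, and $\phi(y)=0$ for $\eta\in[2,4]$. For these times,
$$\bigl|\{x:2\theta<u^j(t,x)<4\theta\}\bigr|=\theta^{q-1}\int_2^4Y\,d\eta\le C\theta^{q-1}\exp\bigl(-\tfrac18\theta^{-\kappa/9}\bigr).$$
By Fatou's lemma, the same bound holds for $u$ at almost all of these times. By the continuity of $u$ and Fatou's lemma again, it holds at $t_*$. Summing over the values $(3/4)^i\theta$, $i\ge0$, we find for small $\theta$ that
$$\bigl|\{x:0<u(t_*,x)<4\theta\}\bigr|\le\exp\bigl(-\tfrac19\theta^{-\kappa/9}\bigr).$$
Together with \eqref{limits} and monotonicity, this shows that the zero set of $u(t_*,\cdot)$ is a half-line $(-\infty,x_*]$. Taking $\theta=(9\log(1/y))^{-9/\kappa}$, we obtain $u(t_*,x_*+y)\ge4\theta$. This proves the theorem.
\end{proof}

\end{document}
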